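\documentclass[a4paper,11pt]{amsart}
\usepackage{enumerate,amsmath,amssymb,amsthm}
\usepackage[height=22.5cm,width=15.5cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newtheorem*{ex}{Example}

\newcommand{\lie}[1]{{\mathfrak{#1}}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\hh}{\widehat{\mathfrak{h}}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Z}{\mathcal{Z}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
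\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{Tr}

\title[Homogeneous spaces of finite type]{Spherical subalgebras, lattices and
homogeneous spaces of finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the closed subgroups of a real semisimple Lie group whose
automorphic forms satisfy a locally uniform finiteness theorem are built from
spherical subalgebras and lattices, up to one case involving odd-dimensional
hyperbolic spaces.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected semisimple Lie group contained in its complexification
$G^\CC$, and let $H$ be a closed subgroup. There are two classical situations in
which the automorphic forms on $X=G/H$ of given $K$-type and infinitesimal
character form a finite-dimensional space. In the first one $H$ is a lattice;
this goes back to Harish-Chandra~\cite{HC}. In the second one $\h$ is
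\emph{spherical}, i.e., $\g$ is the sum of $\h$ and a minimal parabolic
subalgebra; this has been proved by Kobayashi and Oshima in~\cite{KO} (see
also~\cite{KS}). Among algebraic subgroups the finiteness characterizes the
spherical ones~\cite{KO}, which is one of the main reasons for classifying them.
Such classifications are given in~\cite{Ki} and~\cite{KM} for $G$ of real
rank~$1$, and in~\cite{KKPS} for reductive $H$.

Bernstein observed in~\cite{Be} that symmetric spaces and arithmetic quotients
also share a geometric property: they have polynomial growth (for spherical
spaces see~\cite{KKSS2}). More recently, Bernstein and Lapid~\cite{BL} have shown
that Harish-Chandra's theorem holds locally uniformly, in the sense that the
automorphic forms lie in finite-dimensional families depending holomorphically on
the infinitesimal character. We say that $X$ is \emph{of finite type} if a weak
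form of this statement holds, see Definition~\ref{Def:ft}.

In this paper we prove a converse to these finiteness theorems for
\emph{arbitrary} closed subgroups. In order to state it, let $S$ be the
intersection of $G$ with the Zariski closure of $H$. Then $\h$ is an ideal of
$\s$. Let $\hh$ be the smallest ideal containing $\h$ for which
$\lie{d}:=\s/\hh$ is semisimple without compact ideals. We write
$\pi\colon S\to\Aut(\lie{d})$ for the adjoint action and put $\Gamma:=\pi(H)$. We
call $H$ \emph{saturated} if $\h=\hh$. Algebraic subgroups are saturated, and so
are Zariski dense discrete subgroups if $G$ has no compact factors.

The pair $(\s,\hh)$ is called \emph{standard} if $\s$ is spherical and there is a
parabolic subalgebra $\lie{l}'\oplus\lie{u}'$ of $\g$, with nilradical
$\lie{u}'$, such that
\begin{align*}
\lie{l}'&=\g_0\oplus\g_1\oplus\dots\oplus\g_k,\\
\s&=\lie{r}_0\oplus\lie{r}_1\oplus\dots\oplus\lie{r}_k\oplus\lie{v},\\
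\hh&=\lie{r}_0\oplus\h_1\oplus\dots\oplus\h_k\oplus\lie{v}.
\end{align*}
Here the $\g_i$ are ideals of $\lie{l}'$, the $\lie{r}_i\subset\g_i$ are reductive
subalgebras and $\lie{v}\subset\lie{u}'$ is the Lie algebra of the unipotent
radical of $S$. For $i\geq1$ we require that
$[\lie{r}_i,\lie{u}']\subset\lie{v}$ and that $(\g_i,\lie{r}_i,\h_i)$ occurs in
the following table.
\begin{equation*}
\renewcommand*{\arraystretch}{1.2}
\begin{array}{|c|c|c|c|}\hline
\g_i&\lie{r}_i&\h_i&\\ \hline
\text{simple, non-compact}&\g_i&\{0\}&\\
\lie{sp}(n,\FF)&\lie{sp}(1,\FF)\oplus\lie{sp}(n-1,\FF)&\lie{sp}(n-1,\FF)&
n\geq2,\ \FF=\RR,\CC\\ \hline
\end{array}
\end{equation*}

\begin{theorem}\label{Thm:main}
Let $H$ be a closed subgroup of $G$.
\begin{enumerate}[(1)]
\item If $X$ is of finite type, then $X$ has polynomial growth, $(\s,\hh)$ is
standard, $\s/\h$ is reductive and $\Gamma$ is discrete. If moreover no ideal of
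$\lie{d}$ is isomorphic to $\lie{so}(2k+1,1)$, $k\geq1$, then $\Gamma$ is a
lattice in $\Aut(\lie{d})$.
\item If $H$ is saturated, $(\s,\h)$ is standard and $\Gamma$ is a lattice, then
$X$ is of finite type.
\end{enumerate}
\end{theorem}

If $G$ is split, the ideals $\lie{so}(2k+1,1)$ cannot occur, so that we obtain a
necessary and sufficient condition for all saturated subgroups. Two further
special cases are the following.

\begin{corollary}\label{Cor:main}
Let $\g$ be simple, non-compact and not isomorphic to $\lie{so}(2k+1,1)$.
\begin{enumerate}[(1)]
\item A discrete subgroup $H$ is a lattice if and only if $G/H$ is of finite type.
\item If $G$ has real rank $1$ and $G/H$ is of finite type, then $H$ is a lattice
or $\h$ is spherical.
\end{enumerate}
\end{corollary}

The proof passes through a metric characterization of standard pairs, and in
particular of sphericity. Put $D:=\Aut(\lie{d})^\circ$ and
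$\Gamma_0:=\Gamma\cap D$.

\begin{theorem}\label{Thm:growth}
Let $H$ be saturated. If $(\s,\h)$ is not standard, then $X$ has exponential
growth. If it is standard, then $X$ has polynomial growth if and only if
$D/\Gamma_0$ does. In particular, for algebraic $H$ the growth of $X$ is
polynomial if $\h$ is spherical and exponential otherwise.
\end{theorem}

The paper is organized along the steps of the proof. In Section~2 we show by a
dimension count in $L^2(X)$ that finite type implies polynomial growth. In
Section~3 we translate the growth condition into a condition on Lie algebras, and
in Section~4 we show that its solutions are the standard pairs. Section~5 proves
that $\Gamma$ is a lattice. In Section~6 we establish the finiteness statement,
first for spherical subgroups, then for lattices, and finally in general.

Let us indicate the limits of these results. If $\lie{d}$ has an ideal
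$\lie{so}(2k+1,1)$, we show that $D/\Gamma_0$ has polynomial growth but not that
it has finite volume. Theorem~\ref{Thm:main}(2) fails without the saturation
hypothesis, see Remark~\ref{Rem:twist}. Finally, we do not know whether mere
finite-dimensionality of the spaces of automorphic forms is enough in
Theorem~\ref{Thm:main}(1). For discrete subgroups, the relation between growth,
Zariski density and property~(T) goes back to Stuck~\cite{St}, see
also~\cite{Le1}.

\section{Homogeneous spaces of finite type}

We fix a Cartan decomposition $G=K\exp(\lie{p})$. Together with the Killing form
it defines a right invariant Riemannian metric on $G$. Let $|g|$ be the distance
from $g$ to $e$ and let $B_R:=\{g:|g|\leq R\}$. In a faithful matrix
representation $1+|g|$ is comparable to $1+\log\|g\|$. A function on $G$ has
\emph{moderate growth} if it is $O(e^{c|g|})$ for some $c$. Throughout, $c$ and
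$C$ are positive constants which may change from line to line.

We give $X$ the metric $d(x,y):=\inf\{|g|:gx=y\}$. Let $\beta_X(R)$ be the maximal
number of $1$-separated points in $B_RH/H$. Following~\cite{Be}, we say that $X$
has \emph{polynomial growth} if $\beta_X$ is bounded by a polynomial. It has
\emph{exponential growth} if $\beta_X(R)\geq e^{cR}$ for large $R$. Every $B_r$ is
covered by finitely many right translates of $B_\varepsilon$. Hence these notions
do not depend on the separation constant. They are unchanged if $H$ is replaced by
a conjugate or by a closed subgroup of finite index.

Put $\delta(h):=|\det\Ad(h)|_\h|^{-1/2}$ for $h\in H$. The functions on $G$ with
$f(gh)=\delta(h)f(g)$ are the half-densities on $X$, and the square integrable
ones form the unitary representation $L^2(X)$. Let $z_1,\dots,z_r$ be free
generators of the center $\Z(\g)$ of the enveloping algebra $\mathcal{U}(\g)$,
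where $z_1$ is the Casimir element. Let $(\tau,V)$ be a finite-dimensional unitary
representation of $K$ and let $\nu\in\CC^r$. The space $\mathcal{A}(\tau,\nu)$ of
\emph{automorphic forms} consists of the smooth maps $f\colon G\to V$ of moderate
growth such that
\begin{equation*}
f(kgh)=\delta(h)\tau(k)f(g)\quad(k\in K,\ h\in H),\qquad z_if=\nu_if.
\end{equation*}

\begin{definition}\label{Def:ft}
The space $X$ is \emph{of finite type} if for all $\tau$ and $\nu_0$ there are a
neighborhood $\mathcal{N}$ of $\nu_0$ and finitely many maps
$F_i\colon\mathcal{N}\times G\to V$, holomorphic in $\nu$ and with
$|F_i(\nu,g)|\leq Ce^{c|g|}$, such that $\mathcal{A}(\tau,\nu)$ is contained in
the span of the $F_i(\nu,\cdot)$ for every $\nu\in\mathcal{N}$.
\end{definition}

In contrast to~\cite{BL}, we require neither linear independence of the $F_i$ nor
any regularity in the variable $g$.

\begin{rem}\label{Rem:Penney}
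By~\cite{Pe}, for almost every irreducible $\sigma$ the multiplicity of $\sigma$
in $L^2(X)$ is at most the dimension of the space of $(H,\delta)$-equivariant
distribution vectors. Taking matrix coefficients embeds this space into some
$\mathcal{A}(\tau,\nu)$. Thus, if all $\mathcal{A}(\tau,\nu)$ are
finite-dimensional, $L^2(X)$ contains no infinite multiple of a non-zero
representation.
\end{rem}

We first show that the coefficients in Definition~\ref{Def:ft} can be controlled.

\begin{lemma}\label{Lem:coeff}
Let $X$ be of finite type and let $\tau$ be trivial. Then $\mathcal{N}$, the $F_i$
and a finite set $Y\subset G$ can be chosen such that every
$f\in\mathcal{A}(\tau,\nu)$, $\nu\in\mathcal{N}$, equals $\sum c_iF_i(\nu,\cdot)$
with $|c_i|\leq\max_Y|f|$, where the $c_i$ are Borel functions of $(\nu,f|_Y)$.
\end{lemma}

\begin{proof}
Start with any family $F_1,\dots,F_d$. For $1\leq p\leq d$ consider all minors
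$\det\bigl(F_{i_a}(\nu,y_b)\bigr)$ of size $p$, where $y_b\in G$. The ideal
generated by their germs at $\nu_0$ is generated by finitely many of them, say
$m_1,\dots,m_q$. By Cartan's division theorem with bounds
\cite[Theorem~II.D.2]{GR} there is a polydisc $\mathcal{N}'$ around $\nu_0$ on
which every minor $m$ can be written as $\sum a_jm_j$ with holomorphic $a_j$ and
$|a_j|\leq C\sup_\mathcal{N}|m|$.

Suppose that $\nu\in\mathcal{N}'$ and that the $F_i(\nu,\cdot)$ span a space of
dimension $p$. Then the $m_j(\nu)$ are not all zero. Let
$m=\det\bigl(F_{i_a}(\cdot,y_b)\bigr)$ be the first generator of largest modulus
at $\nu$. By Cramer's rule every $f$ in the span satisfies
\begin{equation*}
f(g)=\sum_bf(y_b)\frac{m^{(b)}(\nu,g)}{m(\nu)}
=\sum_{b,j}f(y_b)\frac{m_j(\nu)}{m(\nu)}\,a^{(b)}_j(\nu,g),
\end{equation*}
where $m^{(b)}=\sum_ja_j^{(b)}m_j$ is the minor obtained from $m$ by replacing
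$y_b$ with $g$. The finitely many functions $a^{(b)}_j$, for all choices of $p$
and $m$, are bounded by $Ce^{c|g|}$ and form the required family.
\end{proof}

\begin{proposition}\label{Prop:ftpg}
If $X$ is of finite type, then $\beta_X(R)=O(R^r)$.
\end{proposition}

\begin{proof}
For real $\psi\in C_c(G)$ and $x\in G$ define $\psi_x\in L^2(X)$ by
$\langle f,\psi_x\rangle=\int_G\psi(g)f(gx)\,dg$. Fix a non-zero $K$-biinvariant
$\varphi\in C_c^\infty(G)$ with $\varphi\geq0$. Every $|\psi|$ is dominated by a
finite sum of left translates of $\varphi$. Applying this to $|f|$ gives
$\|\psi_x\|\leq C\|\varphi_x\|$, where $C$ depends only on the support and the
supremum of $|\psi|$. Since $\varphi_{bx}=\varphi(\cdot\,b^{-1})_x$, we obtain
\begin{equation}\label{Eqn:phi}
C^{-1}e^{-c|x|}\leq\|\varphi_x\|\leq Ce^{c|x|}
\qquad\text{and}\qquad\|z_1\varphi_x\|\leq C_0\|\varphi_x\|.
\end{equation}
Likewise all derivatives of $x\mapsto\varphi_x$ have moderate growth.

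Let $\Pi$ be the spectral projection of $L^2(X)^K$ defined by $|z_1|\leq4C_0$.
Then $\|\varphi_x-\Pi\varphi_x\|\leq\frac14\|\varphi_x\|$. Decomposing $L^2(X)$
into irreducible representations identifies the range of $\Pi$ with a space
$L^2(T,\mu)$ of scalar functions, on which $z_i$ acts as multiplication by a
function $\nu_i(t)$. The parameter of a unitary representation with a $K$-fixed
vector has bounded real part, and the bound on $z_1$ bounds its imaginary part.
Hence $\nu(t)$ stays in a compact set.

Let $t\mapsto e_t(x)$ be the complex conjugate of $\Pi\varphi_x$. By the theorems
of Fubini and Sobolev we may choose representatives such that $e_t$ is smooth and
of moderate growth for almost all $t$. We have
$\varphi_{kxh}=\delta(h)\varphi_x$, and applying $z_i$ to
$x\mapsto\langle f,\varphi_x\rangle$ amounts to applying it to $f$. Testing these
identities on countable dense sets shows that $e_t\in\mathcal{A}(1,\nu(t))$ for
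almost all $t$.

We cover the range of $\nu$ by finitely many polydiscs such that
Lemma~\ref{Lem:coeff} holds on the concentric polydiscs of four times the radius,
and we partition $T$ accordingly. On each piece we have
$e_t(x)=\sum c_i(t)F_i(\nu(t),x)$, and $c_i\in L^2(\mu)$ because
$|c_i(t)|\leq\max_Y|e_t|$. Replacing the $F_i$ by their Taylor polynomials of
degree $m$ in $\nu$ causes an error of norm at most $C2^{-m}e^{c|x|}$. The
resulting functions of $t$ lie in a space of dimension $O(m^r)$ which does not
depend on $x$. Taking for $m$ a large multiple of $R$ and using~\eqref{Eqn:phi},
we find a subspace $E\subset L^2(X)$ of dimension $O(R^r)$ whose distance to
$\varphi_x/\|\varphi_x\|$ is at most $\frac12$ for all $x\in B_R$.

If $x_1,\dots,x_n\in B_R$ are sufficiently separated in $X$, the $\varphi_{x_j}$
have disjoint supports and are therefore orthogonal. Computing the trace of the
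projection onto $E$ gives $\frac34n\leq\dim E$.
\end{proof}

\section{Characterization of polynomial growth}

Let $Q_0=MAN$ be a minimal parabolic subgroup with $\lie{a}\subset\lie{p}$. We
denote opposite unipotent radicals by a minus sign. We recall the local structure
theorem \cite[Theorem~2.3]{KKS} and the polar decomposition
\cite[Theorem~5.13]{KKSS}, see also~\cite{KKSS2}, \cite{KK} and
\cite[Section~2]{DKKS}.

\begin{theorem}\label{Thm:LST}
Let $S$ be a spherical algebraic subgroup of $G$. After conjugating $S$, the set
$Q_0S$ is open and the following holds.
\begin{enumerate}[(1)]
\item There is a parabolic subgroup $Q=LU\supset Q_0$ with $L\supset MA$ such that
$Q\cap S=L\cap S$ and such that $\s$ contains the sum $\lie{l}_{\rm n}$ of the
non-compact simple ideals of $\lie{l}$.
\item Write $\s$ as the sum of $\lie{l}\cap\s$ and the graph of a linear map
$T\colon\lie{u}^-\to\lie{u}\oplus(\lie{l}\cap\s)^{\perp_{\lie{l}}}$. Let $A^-$ be
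the set of $a\in A$ such that $a^\lambda\leq1$ for all $\lie{a}$-weights $\lambda$
occurring in $T$. Then $G=\Omega A^-WS$ for a compact set $\Omega$ and a finite
set $W\subset G\cap\exp(i\lie{a})S^\CC$.
\end{enumerate}
\end{theorem}

\begin{rem}\label{Rem:limits}
For $a\in A^-$ and $w\in W$, the algebra $\Ad(aw)\s$ is the sum of
$\lie{l}\cap\s$ and the graph of a map $\lie{u}^-\to\lie{q}$ of uniformly bounded
norm. Hence every subalgebra in the closure of $\Ad(G)\s$ in the Grassmannian is
spherical.
\end{rem}

We return to the notation of the introduction. Whenever $\s$ is spherical, we
conjugate $H$ such that Theorem~\ref{Thm:LST} applies. We write $A_L$ for the
intersection of $A$ with the center of $L$. Note that
$\lie{a}=\lie{a}_L\oplus(\lie{a}\cap\lie{l}_{\rm n})$.

\begin{proposition}\label{Prop:crit}
If $X$ does not have exponential growth, then $\s$ is spherical and
\begin{equation}\label{Eqn:crit}
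\s=\h+(\lie{l}\cap\s).
\end{equation}
\end{proposition}

\begin{proof}
Suppose first that $\s$ is not spherical. By Rosenlicht's theorem there is a
non-constant rational function $f$ on $G^\CC$ which is left $Q_0$-invariant and
right $S$-invariant. Let $\mathcal{V}\subset G$ be a small ball near whose closure
$f$ is regular with $df\neq0$. Let $a_t=\exp(tY)$, where all roots of $\lie{n}$
are negative on $Y\in\lie{a}$. For small $\varepsilon$ every $g\in B_\varepsilon$
can be written as $g=qn^-$ with small factors $q\in Q_0$ and $n^-\in N^-$. If
$y,y'\in\mathcal{V}$ satisfy $a_ty'H=ga_tyH$, then
\begin{equation*}
f(y')=f(a_t^{-1}n^-a_ty)=f(y)+O(e^{-ct}).
\end{equation*}
Hence $a_t\mathcal{V}H/H$ contains at least $C^{-1}e^{ct}$ points which are
$\varepsilon$-separated, and $X$ has exponential growth.

Now suppose that $\s$ is spherical and that~\eqref{Eqn:crit} fails. We choose
$Y\in\lie{a}_L$ on which all roots of $\lie{u}$ are negative, and a small
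neighborhood $\mathcal{V}$ of $e$ in $S$. Let $s,s'\in\mathcal{V}$ satisfy
$a_ts'H=ga_tsH$ with $g\in B_\varepsilon$. Then $\sigma:=a_t^{-1}ga_t$ lies in
$S$. Decomposing $g$ according to $ULU^-$ we get $\sigma=ulu^-$, where $u\in U$,
$|l|\leq C\varepsilon$ and $|u^-|=O(e^{-ct})$. Since $\lie{q}+\s=\g$, we can write
$u^-=u_1l_1s_1$ with factors in $U$, $L$ and $S$ of length $O(e^{-ct})$. The
element $\sigma s_1^{-1}=ulu_1l_1$ lies in $Q\cap S=L\cap S$, so it equals its
Levi component $ll_1$. Thus
\begin{equation*}
\sigma=ll_1s_1\qquad\text{with }ll_1\in L\cap S.
\end{equation*}
In particular the element $s'^{-1}\sigma s$ of $H$ is close to $e$. It lies in
$H^\circ$ if $\varepsilon$ and $\mathcal{V}$ are small and $t$ is large.
Consequently the image of $s'$ in the Lie group $S/H^\circ$ has distance
$O(e^{-ct})$ from the image of $(L\cap S\cap B_1)s$. The latter is a compact piece
of an immersed submanifold of positive codimension. For given $s$, the possible
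$s'$ therefore form a set of measure $O(e^{-ct})$. Again $X$ has exponential
growth.
\end{proof}

\begin{lemma}\label{Lem:LD}
Suppose that $\s$ is spherical and satisfies~\eqref{Eqn:crit}. Then $\s/\h$ is
reductive and some ideal $\lie{l}_D$ of $\lie{l}_{\rm n}$ is mapped isomorphically
onto $\lie{d}$. Moreover, $\Gamma$ is discrete and
$\beta_{D/\Gamma_0}(R)\leq C\beta_X(CR)$.
\end{lemma}

\begin{proof}
The first two claims hold since $\lie{l}\cap\s$ is the direct sum of
$\lie{l}_{\rm n}$, a compact ideal and an Abelian ideal.

The group $\Lambda:=(H\cap S^\circ)/H^\circ$ is discrete in $S^\circ/H^\circ$. The
derived group of $S^\circ/H^\circ$ is semisimple with finite center, so that its
projection to $D$ is proper. Hence $\pi([\Lambda,\Lambda])$ is discrete. It is
Zariski dense in $D$ and normalized by $\Gamma$. The identity component of the
closure of $\Gamma$ centralizes it and is therefore trivial.

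Let $L_D$ be the connected subgroup with Lie algebra $\lie{l}_D$. The ball of
radius $R$ in $D$ lifts to $L_D\cap B_{CR}$. If $l'H=glH$ with $l,l'\in L_D$ and
$g\in B_\varepsilon$, then $g\in S$, and $\pi(l)\Gamma_0$ is close to
$\pi(l')\Gamma_0$. This proves the inequality.
\end{proof}

For saturated subgroups there is a converse.

\begin{proposition}\label{Prop:pg}
If $H$ is saturated and if $\s$ is spherical and satisfies~\eqref{Eqn:crit}, then
$\beta_X(R)\leq CR^{\dim\lie{a}}\beta_{D/\Gamma_0}(CR)$ for $R\geq1$.
\end{proposition}

\begin{proof}
The group $\exp(i\lie{a})$ normalizes every ideal of $\lie{l}_{\rm n}^\CC$, and
$S^\CC$ normalizes $\h^\CC$. For $w\in W$ we thus have
$\Ad(w^{-1})\lie{l}_{\rm n}\subset\s=\Ad(w^{-1})\lie{l}_D\oplus\h$. In particular
$G=\Omega A_LWS$. After enlarging $\Omega$, the function
$g\mapsto\min\{\|a\|:a\in A_L,\ g\in\Omega aWS\}$ is semialgebraic and locally
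bounded, hence polynomially bounded in $\|g\|$. So every $g\in B_R$ is of the form
$\omega aws$ with $|a|,|s|\leq CR$.

Let $s_j$ represent the components of $S$. Since $S^\circ=w^{-1}L_DwH^\circ$, we
obtain $gH=\omega alws_jH$ with $l\in L_D$ and $|l|\leq CR$. The stabilizer of
$ws_jH$ in $L_D$ is mapped onto a subgroup of finite index in $\Gamma_0$ by a
finite covering $L_D\to D$. Hence the points $lws_jH$ are covered by
$C\beta_{D/\Gamma_0}(CR)$ sets of the form $(B_1\cap L_D)x$. As $A_L$ is Abelian
and commutes with $L_D$, the claim follows.
\end{proof}

\begin{rem}\label{Rem:twist}
Let $G={\rm SL}(2,\RR)^2$, with standard basis $(E_i,Y_i,F_i)$ in the $i$-th
factor, and let $H$ be connected with $\h=\RR(E_1+Y_2)\oplus\RR E_2$. Then $\s$ is
spanned by $E_1,Y_2,E_2$, both $\h$ and $\s$ are spherical, and $\lie{d}=\{0\}$.
The points $\exp(nE_1)H$, $n\geq2$, are uniformly separated and have distance
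$O(\log n)$ from the base point. So $X$ has exponential growth and is not of
finite type.
\end{rem}

\section{Classification of the pairs $(\s,\hh)$}

In this section we solve~\eqref{Eqn:crit} modulo $\hh$. The method is a comparison
of trace forms in the spirit of~\cite{AVE}.

We write $\kappa(\lie{m})$ for the dual Coxeter number of a complex simple Lie
algebra $\lie{m}$. If $\xi$ is the coroot of a long root, then
$\tr_{\lie{m}}(\ad\xi)^2=4\kappa(\lie{m})$. An embedding of Dynkin index $1$ maps
long root vectors to long root vectors, and it does not decrease $\kappa$.

\begin{theorem}\label{Thm:class}
Let $\s$ be spherical. Then $\s=\hh+(\lie{l}\cap\s)$ holds if and only if
$(\s,\hh)$ is standard.
\end{theorem}

\begin{proof}
Suppose that $\s=\hh+(\lie{l}\cap\s)$ and choose $\lie{l}_D$ as in
Lemma~\ref{Lem:LD}. Let $\s=\lie{r}\oplus\lie{v}$ be an algebraic Levi
decomposition with $\lie{l}_{\rm n}\subset\lie{r}$, and identify $\lie{d}$ with an
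ideal of $\lie{r}$. By~\cite{BT} there is a parabolic subalgebra
$\lie{l}'\oplus\lie{u}'$ with $\lie{r}\subset\lie{l}'$ and
$\lie{v}\subset\lie{u}'$. Let $\lie{d}_1$ be a simple ideal of $\lie{d}$ and let
$\lie{l}_1$ be the corresponding ideal of $\lie{l}_D$. The inclusion
$\lie{l}_1\to\lie{r}$ is the sum of an isomorphism $\phi_1$ onto $\lie{d}_1$ and a
homomorphism $\phi_2$ into $\lie{r}\cap\hh$.

Let $\lie{j}$ be a simple ideal of $\lie{l}_1^\CC$. Let $E\in\lie{j}$ be a long
root vector and let $\xi$ be the corresponding coroot. For an $\lie{l}_1$-module
$V$ put $t(V):=\tr_{V^\CC}\xi^2$. This number is non-negative, and it vanishes
only if $\lie{l}_1$ acts trivially. We have
$\s/(\lie{l}\cap\s)\cong\g/\lie{q}\cong\lie{u}^*$, and $\lie{l}_1$ is an ideal of
$\lie{l}$. Therefore $2t(\s)=t(\g)+t(\lie{l}_1)$. Inserting
$t(\s)=t(\lie{r})+t(\lie{v})$ and $t(\g)=t(\lie{l}')+2t(\lie{u}')$ yields
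\begin{equation}\label{Eqn:trace}
2t(\lie{r})-t(\lie{l}')-t(\lie{l}_1)=2t(\lie{u}'/\lie{v})\geq0.
\end{equation}

If $\phi_2=0$, then $t(\lie{r})=t(\lie{l}_1)\leq t(\lie{l}')$.
By~\eqref{Eqn:trace}, the algebra $\lie{d}_1=\lie{l}_1$ acts trivially on
$\lie{l}'/\lie{l}_1$ and on $\lie{u}'/\lie{v}$. This is the first line of the
table.

Let now $\phi_2\neq0$. The element $E$ is a root vector of $\g^\CC$, and the
minimal Levi subalgebras containing it are conjugate \cite[Theorem~8.1.1]{CM}.
Hence $E$ is a root vector in a simple ideal $\lie{m}$ of $\lie{l}'^\CC$, and
$\lie{j}\subset\lie{m}$. If non-zero homomorphisms of $\lie{j}$ have commuting
images, their sum is non-zero. Thus the projections of $\lie{j}$ to the simple
ideals of $\lie{r}^\CC$ all lie in $\lie{m}$. Their Dynkin indices add up to the
index of $\lie{j}$ in $\lie{m}$, which is therefore at least $2$. So $\lie{m}$ has
two root lengths and $E$ belongs to a short root.

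In $G_2$ the index of $\lie{j}$ would be $3$, while two commuting simple
subalgebras have indices $1$ and $3$. Hence $\lie{m}$ is of type $B$, $C$ or $F_4$
and the index is $2$. It follows that $\phi_2(\lie{j})$ lies in a single simple
ideal $\lie{c}\subset\lie{m}$ of $\lie{r}^\CC$, and that $\phi_1(\lie{j})$,
$\phi_2(\lie{j})$ and $\lie{c}$ have index $1$ in $\lie{m}$. We get
$t(\lie{r})=4\kappa(\lie{j})+4\kappa(\lie{c})$, $t(\lie{l}')=8\kappa(\lie{m})$ and
$t(\lie{l}_1)=4\kappa(\lie{j})$. Now~\eqref{Eqn:trace} reads
\begin{equation}\label{Eqn:cox}
\kappa(\lie{j})+2\kappa(\lie{c})\geq2\kappa(\lie{m}).
\end{equation}
Each of $\phi_1(\lie{j})$ and $\lie{c}$ centralizes a long root $\lie{sl}(2)$ of
$\lie{m}$. We consider the three types in turn.

For $F_4$ this centralizer is $\lie{sp}(3)$. The left hand side
of~\eqref{Eqn:cox} is then at most $12$, while the right hand side is $18$.

For $B_n$ with $n\geq3$ the centralizer is $\lie{sl}(2)\oplus\lie{so}(2n-3)$, so
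$\kappa(\lie{c})\leq\max(2,2n-5)$. The simple ideal of $\g^\CC$ containing
$\lie{m}$ is of type $B$ or $F_4$, and $\lie{j}$ is generated by short simple
roots of it. Thus $\kappa(\lie{j})\leq3$. This contradicts~\eqref{Eqn:cox}, since
$\kappa(\lie{m})=2n-1$.

For $C_n$ with $n\geq2$ the simple subalgebras of index $1$ are the standard
$\lie{sp}(a)$. So $\lie{j}\cong\lie{sp}(a)$ and $\lie{c}=\lie{sp}(b)$ with
$a+b\leq n$, and~\eqref{Eqn:cox} becomes $a+2b\geq2n-1$. This forces $a=1$ and
$b=n-1$, and then equality holds. By~\eqref{Eqn:trace} the ideal of $\lie{r}^\CC$
generated by $\lie{j}$, which is $\phi_1(\lie{j})\oplus\lie{c}$, acts trivially on
$(\lie{u}'/\lie{v})^\CC$. Its centralizer in $\lie{m}$ is zero, so the other
ideals of $\lie{r}^\CC$ have no component in $\lie{m}$.

It remains to determine the real form. If $\lie{m}$ is not stable under complex
conjugation, we obtain the second line of the table with $\FF=\CC$. If it is
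stable, then so are $\phi_1(\lie{j})=\lie{m}\cap\lie{d}^\CC$ and $\lie{c}$. Hence
$\lie{d}_1\cong\lie{sl}(2,\RR)$, and $\lie{m}$ contains a real nilpotent element
of rank one. This excludes the real forms $\lie{sp}(p,q)$ and gives the second
line with $\FF=\RR$. Different ideals of $\lie{d}$ lead to different ideals of
$\lie{l}'$, so $(\s,\hh)$ is standard.

Conversely, let $(\s,\hh)$ be standard. The open $L'U'$-orbit in $G/Q_0$ is
$U'\times\mathcal{F}$, where $\mathcal{F}$ is the flag manifold of $L'$. The
algebra $\lie{r}\cong\s/\lie{v}$ acts on
$(\exp(\lie{v})\backslash U')\times\mathcal{F}$, and for $i\geq1$ the ideal
$\lie{r}_i$ acts trivially on the first factor. The isotropy algebra of a generic
flag in $\lie{r}_i$ maps onto a minimal parabolic subalgebra of $\lie{r}_i/\h_i$.
This is clear for the first line of the table. For the second line, a generic
isotropic plane in $\FF^2\oplus\FF^{2n-2}$ is a graph over $\FF^2$. Its stabilizer
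maps onto ${\rm Sp}(1,\FF)$, and the line of the flag cuts out a Borel subgroup.

As the $S$-orbit of $eQ_0$ is open, we conclude that the image of
$\s\cap\lie{q}_0\subset\lie{l}\cap\s$ in $\lie{d}$ contains a parabolic
subalgebra. The image of $\lie{l}\cap\s$ is reductive and hence equals $\lie{d}$.
\end{proof}

Theorem~\ref{Thm:growth} follows by combining this with
Propositions~\ref{Prop:crit} and~\ref{Prop:pg} and Lemma~\ref{Lem:LD}.

\begin{ex}
Let $\Lambda\subset{\rm Sp}(1,\RR)$ be a lattice. Then
${\rm Sp}(n,\RR)/\bigl(\Lambda\times{\rm Sp}(n-1,\RR)\bigr)$ has polynomial growth
and, as we shall see, is of finite type. Here $H$ is neither spherical nor
discrete, and it lies in no proper parabolic subgroup. It is a split counterpart
of the spherical subgroup ${\rm Sp}(n-1,1)\subset{\rm Sp}(n,1)$ from~\cite{KM},
for which the omitted factor ${\rm Sp}(1)$ is compact. On the other hand, the
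diagonal lattice in ${\rm SL}(n,\RR)^2$ and the subgroup
${\rm SL}(n,\mathbb{Z})\ltimes\mathbb{Z}^n$ of ${\rm SL}(n+1,\RR)$ give spaces of
exponential growth.
\end{ex}

\section{The discrete part}

In this section we prove that $\Gamma$ is a lattice. The factors of $D$ without
property~(T) are treated by means of Poincar\'e series. We use the non-vanishing
argument by concentration of mass from~\cite{Mu} and the density argument for
invariant random subgroups from~\cite{ABB}.

\begin{lemma}\label{Lem:Poincare}
Let $D_1$ be a product of connected adjoint groups with Lie algebras of the form
$\lie{su}(n,1)$ or $\lie{so}(2k,1)$. Let $\Gamma_1\subset D_1$ be a discrete
subgroup such that $D_1/\Gamma_1$ has polynomial growth and infinite volume. Then
some irreducible representation occurs in $L^2(D_1/\Gamma_1)$ with infinite
multiplicity.
\end{lemma}

\begin{proof}
The volume of balls in $D_1/\Gamma_1$ grows at most polynomially. Hence the
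normalized Haar measures on a suitable sequence of balls are asymptotically
invariant. We push them forward by the stabilizer map to the compact space of
closed subgroups of $D_1$ and take a weak limit. This is an invariant probability
measure. Since the volume is infinite, it is supported on limits of stabilizers of
points $x_j\to\infty$. By Furstenberg's lemma, applied to the Grassmannians, the
Lie algebra of almost every such limit is an ideal. By Zassenhaus' lemma it is
nilpotent. So some limit $\Lambda$ is discrete.

Choose a point of the symmetric space $\mathcal{X}$ of $D_1$ whose stabilizer in
$\Lambda$ is trivial. Non-trivial elements of the stabilizers of the $x_j$ cannot
tend to $e$, since otherwise suitable powers would show that $\Lambda$ is not
discrete. We thus find $\varepsilon>0$ and infinitely many points
$o_j\in\mathcal{X}$ whose $\varepsilon$-balls embed disjointly into
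$\Gamma_1\backslash\mathcal{X}$.

Next we claim that each factor of $\mathcal{X}$ carries, for arbitrarily large
$p$, a Casimir eigensection of a homogeneous Hermitian bundle with pointwise norm
$\cosh(t/2)^{-2p}$. Here $t$ is the suitably normalized distance to the origin. On
the complex ball we take $(dz_1\wedge\dots\wedge dz_n)^{\otimes m}$.

On the real hyperbolic space of dimension $2k$ we take the representation of
${\rm SO}(2k)$ with highest weight $(m,\dots,m)$. Its restriction to
${\rm SO}(2k-1)$ is irreducible, and the two Casimir eigenvalues differ by
$m(m+k-1)$. If the section $v$ is parallel along the geodesics from the origin,
then
\begin{equation*}
\nabla^*\nabla\bigl(u(t)v\bigr)=
\bigl(-u''-(2k-1)\coth(t)u'+m(m+k-1)\tanh^2(t/2)u\bigr)v.
\end{equation*}
For $u=\cosh(t/2)^{-2p}$ with $p=m+k-1$ the right hand side equals $pk\,uv$. This
proves the claim.

Let $\phi_j$ be the product of such sections, centered at $o_j$. For large $p$
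more than half of its $L^1$-norm lies in the $\varepsilon$-ball around $o_j$.
Hence the series $\sum_{\gamma\in\Gamma_1}\gamma\cdot\phi_j$ are linearly
independent integrable sections on $\Gamma_1\backslash\mathcal{X}$. They are
bounded because the orbit $\Gamma_1o_j$ is $2\varepsilon$-separated, so they are
square integrable. A group of real rank $1$ has only finitely many irreducible
unitary representations with a given $K$-type and Casimir eigenvalue. The lemma
follows.
\end{proof}

\begin{proposition}\label{Prop:lattice}
If $X$ is of finite type and $\lie{d}$ has no ideal $\lie{so}(2k+1,1)$, then
$\Gamma$ is a lattice.
\end{proposition}

\begin{proof}
By Propositions~\ref{Prop:ftpg} and~\ref{Prop:crit} and Lemma~\ref{Lem:LD}, the
group $\Gamma$ is discrete and $D/\Gamma_0$ has polynomial growth. The closed
subgroup $\widehat{H}:=\pi^{-1}(\Gamma)$ has Lie algebra $\hh$. Since $\s/\h$ is
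reductive, $S$ acts on $\hh/\h$ with determinant $\pm1$, so the characters
$\delta$ of $H$ and of $\widehat{H}$ agree on $H$. Thus automorphic forms for
$\widehat{H}$ are automorphic forms for $H$. We apply Remark~\ref{Rem:Penney} to
\begin{equation*}
L^2(G/\widehat{H})=\Ind_S^GL^2\bigl(\pi(S)/\Gamma\bigr).
\end{equation*}
It shows that no irreducible representation occurs with infinite multiplicity in
$L^2(\pi(S)/\Gamma)$. As $D$ has finite index in $\pi(S)$, the same is true for
$L^2(D/\Gamma_0)$.

Let $D'$ be the product of the simple factors of $D$ with property~(T). Because of
the polynomial growth $L^2(D/\Gamma_0)$ has almost invariant vectors, hence a
non-zero $D'$-invariant vector. As a function on $D$ this vector is right
invariant under the closure $\Lambda$ of $D'\Gamma_0$. Since $\Gamma_0$ is Zariski
dense, $\Lambda^\circ$ is a product of simple factors of $D$, and $\Lambda$ is
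unimodular. By Fubini's theorem $\Lambda/\Gamma_0$ has finite volume.

Put $D_1:=D/\Lambda^\circ$ and $\Gamma_1:=\Lambda/\Lambda^\circ$. Then
$L^2(D_1/\Gamma_1)\subset L^2(D/\Gamma_0)$, and $D_1/\Gamma_1$ has polynomial
growth. By Lemma~\ref{Lem:Poincare} it has finite volume, and therefore so has
$D/\Gamma_0$.
\end{proof}

Together with Theorem~\ref{Thm:class} this completes the proof of
Theorem~\ref{Thm:main}(1).

\section{The finiteness theorem}

\subsection{Notation}

It will be necessary to allow matrices as eigenvalues. Let $(\tau,V)$ be a
finite-dimensional unitary representation of $K$, and let $A_i(\nu)\in\End(V)$
depend holomorphically on a parameter $\nu$ in some complex vector space. We
consider smooth maps $f\colon G\to V$ with
\begin{equation}\label{Eqn:system}
f(kg)=\tau(k)f(g),\qquad z_if=A_i(\nu)f.
\end{equation}
All constants below are uniform for $\nu$ in a bounded set.

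The Casimir elements of $G$ and $K$ combine to a right invariant elliptic equation
for $f$ with analytic coefficients and scalar principal part. Hence the left
derivatives of $f$ at $g$ are bounded by $C\sup_{B_1g}|f|$. Moreover, all
solutions extend holomorphically to a fixed connected neighborhood $\mathcal{O}$
of $B_2$ in $G^\CC$. We write $J^mf(g)$ for the vector of left derivatives of
order at most $m$.

\subsection{The spherical case}

Given a subalgebra $\lie{e}$, we call $f$ \emph{$\lie{e}$-equivariant} if its
right derivative along every $Y\in\lie{e}$ is $-\frac12\tr(\ad Y|_{\lie{e}})f$.
The following is a uniform version of the upper bound in~\cite{KO}. As
in~\cite{KS}, the proof reduces to ordinary differential equations.

\begin{proposition}\label{Prop:sph}
Let $\lie{e}_0$ be a spherical algebraic subalgebra. There are an integer $m$, a
point $x_0\in G$ and linear maps $\Phi(\nu,g)$, holomorphic in $\nu$ and of norm
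at most $Ce^{c|g|}$, such that $f(g)=\Phi(\nu,g)J^mf(x_0)$ for every
$\lie{e}_0$-equivariant solution $f$ of~\eqref{Eqn:system}.
\end{proposition}

\begin{proof}
Let $\mathcal{C}$ be the closure of $\Ad(G)\lie{e}_0$ and let
$\lie{e}\in\mathcal{C}$. By Remark~\ref{Rem:limits} some conjugate of $\lie{e}$ is
transversal to $\lie{q}_0$. Applying a one-parameter subgroup of $A$ which expands
$\lie{n}^-$, we see that a limit of conjugates of $\lie{e}$ contains $\lie{n}^-$.
The orthogonal complement of $\lie{k}+\lie{n}^-$ in $\g^\CC$ is $\lie{a}^\CC$,
which contains no non-zero nilpotent element. This is an open condition. So for
some $x\in G$ the spaces $\lie{k}$ and $\Ad(x)\lie{e}$ and the symbols of the
$z_i$ have only the origin as common zero. They generate an ideal of $S(\g^\CC)$
containing $S^{m+1}(\g^\CC)$ for some $m$.

This inclusion is certified by the non-vanishing of a minor $\Delta(x,\lie{e}')$
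which is polynomial in $x\in G^\CC$ and continuous in $\lie{e}'$ near $\lie{e}$.
By compactness the same $m$ works for all $\lie{e}\in\mathcal{C}$. Let $f$ be an
$\lie{e}'$-equivariant solution. Where $\Delta(x,\lie{e}')\neq0$, the equations
for $f$ express $J^{m+1}f(x)$ linearly through $J^mf(x)$. Along paths in
$\mathcal{O}\cap\{\Delta\neq0\}$ the vector $J^mf$ thus solves a linear
differential equation whose coefficients are holomorphic in $\nu$.

Choose $x_{\lie{e}}\in B_1$ with $\Delta(x_{\lie{e}},\lie{e})\neq0$. Every
$x\in B_2$ is the center of a holomorphic disc in $\mathcal{O}$ whose boundary
avoids the zeros of $\Delta(\cdot,\lie{e})$. We join $x_{\lie{e}}$ to the boundary
points by paths avoiding these zeros. Since $B_2$ is compact, the paths can be
chosen of bounded length and inside a fixed compact set on which
$\Delta(\cdot,\lie{e})$ does not vanish. Solving the differential equation and
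averaging over the boundary of the disc gives
\begin{equation}\label{Eqn:local}
J^mf(x)=\Phi_{\lie{e}}(\nu,\lie{e}',x)J^mf(x_{\lie{e}})\qquad(x\in B_2)
\end{equation}
for all $\lie{e}'$ in a neighborhood of $\lie{e}$. The matrices $\Phi_{\lie{e}}$
are holomorphic in $\nu$ and uniformly bounded. Finitely many of these
neighborhoods cover $\mathcal{C}$.

Given $g$, choose $g_0=e,g_1,\dots,g_n=g$ with $g_{j+1}g_j^{-1}\in B_1$ and
$n\leq|g|+1$. The solution $f_j:=f(\cdot\,g_j)$ is
$\Ad(g_j)\lie{e}_0$-equivariant. Let $x_j\in B_1$ be the point attached to the
first of our neighborhoods that contains $\Ad(g_j)\lie{e}_0$. Then
$J^mf_{j+1}(x_{j+1})=J^mf_j(x_{j+1}g_{j+1}g_j^{-1})$ and $f(g)=f_n(e)$. Hence we
may take for $\Phi(\nu,g)$ a product of $n+1$ matrices from~\eqref{Eqn:local},
followed by the projection to $V$.
\end{proof}

\subsection{The lattice case}

For congruence subgroups the next statement is essentially contained
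in~\cite{BL}. We give a proof by a compactness argument which covers all lattices.

Let $\Lambda$ be a lattice in a group $G$ without compact factors, and let $\rho$
be the distance to the base point in $K\backslash G/\Lambda$. After passing to a
subgroup of finite index, $\Lambda$ is a product of arithmetic lattices and
lattices of rank one~\cite{Ma}. Reduction theory \cite{Bo,GaR} then provides
finitely many parabolic subgroups $P_j=M_jA_jN_j$ with $\lie{a}_j\subset\lie{p}$
and compact sets $\omega_j\subset P_j$ with the following properties.
\begin{enumerate}[(a)]
\item The sets $KA_j^0\omega_j$ cover $G/\Lambda$, where $A_j^0$ is a translate of
the negative chamber in $A_j$.
\item For $Y$ in the closed negative chamber, let $U_Y\subset N_j$ correspond to
the negative eigenspaces of $\ad Y$. Then $U_Y$ is normal in $P_j$ and
$\Lambda\cap U_Y$ is cocompact in $U_Y$.
\item We have $\rho(ka\omega\Lambda)=|\log a|+O(1)$ on $KA_j^0\omega_j$.
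\end{enumerate}
In the arithmetic case (c) follows from Siegel's conjecture, proved in~\cite{Ji}
and~\cite{Le2}.

\begin{proposition}\label{Prop:lat}
Near every $\nu_0$ there are finitely many maps $F_i(\nu,g)$, holomorphic in $\nu$
and bounded by $Ce^{c|g|}$, whose span contains all right $\Lambda$-invariant
solutions of~\eqref{Eqn:system} of moderate growth.
\end{proposition}

\begin{proof}
Let $Y\in\lie{p}$ be a unit vector and let $F$ be a right $U_Y$-invariant solution
of~\eqref{Eqn:system}. On such functions $\Z(\g)$ acts through the Harish-Chandra
homomorphism for the centralizer of $Y$, and $Y$ is integral over its image. Hence
$t\mapsto F(g\exp(-tY))$ solves a linear differential equation with constant
coefficients which are bounded independently of $Y$. Consequently there is
$c_0>0$ such that this function cannot be $O(e^{-c_0t})$ for $t\to\infty$ unless
it vanishes.

Fix $c_1\geq c_0$. For $0\leq R\leq\infty$ put
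\begin{equation*}
w_R:=\exp\bigl(c_0\rho+(c_1-c_0)\max(\rho-R,0)\bigr),\qquad
\|f\|_R:=\sup|f|/w_R.
\end{equation*}
We claim that there are a constant $C$ and a finite set $\Sigma\subset G/\Lambda$
such that
\begin{equation}\label{Eqn:apriori}
\|f\|_R\leq C\Bigl(\max_\Sigma|f|+\sum_i\|z_if-A_i(\nu)f\|_R\Bigr)
\end{equation}
for all $R$ and all smooth $K$-equivariant $f\colon G/\Lambda\to V$ with
$\|f\|_R<\infty$.

Otherwise we find $f_n$, $R_n$ and $\nu_n\to\nu$ such that $\|f_n\|_{R_n}=1$, the
sum in~\eqref{Eqn:apriori} tends to zero, and $f_n\to0$ pointwise on a dense set.
Choose $x_n$ with $|f_n(x_n)|\geq\frac12w_{R_n}(x_n)$. By elliptic regularity a
subsequence of the maps $g\mapsto f_n(gx_n)/w_{R_n}(x_n)$ converges locally
uniformly to a solution $F$ with $F(e)\neq0$. Since $f_n\to0$ on a dense set, the
points $x_n$ tend to infinity.

Passing to a subsequence, we write $x_n=k_na_n\omega_n\Lambda$ as in (a) with
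fixed $j$, where $k_n\to k$ and $\log a_n/|\log a_n|\to Y_0$. Put $Y:=\Ad(k)Y_0$.
The elements $a_n$ contract $U_{Y_0}$. By (b), every element of $U_Y$ is therefore
a limit of elements stabilizing $x_n$, and $F$ is right $U_Y$-invariant. By (c) we
have
\begin{equation*}
\limsup_n\bigl(\rho(\exp(-tY)x_n)-\rho(x_n)\bigr)\leq C-t\qquad(t\geq0).
\end{equation*}
Thus $F(\exp(-tY))=O(e^{-c_0t})$, which contradicts $F(e)\neq0$. This
proves~\eqref{Eqn:apriori}.

A solution $f$ of moderate growth is $O(e^{c_1\rho})$ for some $c_1$. Letting
$R\to\infty$ in~\eqref{Eqn:apriori} shows that $f$ lies in the Banach space
$\mathcal{B}$ of all maps $G/\Lambda\to V$ which are $O(e^{c_0\rho})$. Now we
use~\eqref{Eqn:apriori} with $c_1=c_0$ and $\nu=\nu_0$, and we apply the
Hahn--Banach theorem to each point evaluation. This yields bounded operators
$T_0\colon V^\Sigma\to\mathcal{B}$ and $T_i\colon\mathcal{B}\to\mathcal{B}$ such
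that every such solution satisfies
\begin{equation*}
f=T_0(f|_\Sigma)+\sum_iT_i\bigl(A_i(\nu)-A_i(\nu_0)\bigr)f.
\end{equation*}
For $\nu$ near $\nu_0$ we solve for $f$ by a Neumann series, which proves the
proposition.
\end{proof}

\subsection{The general case}

Let $H$ be saturated, let $(\s,\h)$ be standard and let $\Gamma$ be a lattice. By
Theorem~\ref{Thm:class} and Lemma~\ref{Lem:LD} we have $\s=\lie{l}_D\oplus\h$. The
group $\Lambda:=H\cap L_D$ is a lattice in $L_D$, and $\delta$ is trivial on it.
Put $K_D:=K\cap L_D$. In order to combine the two preceding propositions we need
two lemmas. The first one is modelled on the finiteness theorem in~\cite{Kn}.

\begin{lemma}\label{Lem:integral}
For every $z\in\Z(\lie{l}_D)$ there is a monic polynomial $P$ with coefficients in
$\Z(\g)$ such that right differentiation by $P(z)$ annihilates all
$\h$-equivariant functions.
\end{lemma}

\begin{proof}
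Let $\gamma\colon\Z(\g)\to\Z(\lie{l})$ be the projection along
$\lie{u}\,\mathcal{U}(\g)$. Since $\Z(\lie{l})$ is integral over the image of
$\gamma$, we can choose $P$ such that $z$ is a root of $\gamma(P)$. Then $P(z)F$
vanishes on $L$ for every left $U$-invariant function $F$.

Let $H_1\subset G^\CC$ be the connected algebraic group with Lie algebra $\h^\CC$.
Let $H_2$ be generated by its derived group and its unipotent radical. As $H_2$
has no non-trivial characters, $G^\CC/H_2$ is quasi-affine. The group $L_D$
normalizes $H_2$ and commutes with the torus $H_1/H_2$. So $P(z)$ defines an
invariant differential operator on $G^\CC/H_2$ commuting with this torus.

The $G^\CC$-module $\CC[G^\CC/H_2]$ is generated by $U$-invariant eigenfunctions
$F$ of the torus. For these, $P(z)F$ is again such a function and vanishes on
$L^\CC$. Hence it vanishes on $U^\CC L^\CC H_1$, which is dense because
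$\lie{q}+\h=\g$. A differential operator which kills all regular functions on a
quasi-affine variety is zero. Thus $P(z)\in\mathcal{U}(\g)\h_2$, and $\h_2$
annihilates every $\h$-equivariant function.
\end{proof}

\begin{lemma}\label{Lem:slice}
Every $g\in G$ can be written as $g=kylh$, where $k\in K$, $y$ centralizes $K_D$,
$l\in L_D$, $h\in H^\circ$, and $|y|,|l|,|h|\leq C(1+|g|)$.
\end{lemma}

\begin{proof}
Let $a\in A_L$ expand $\lie{u}^-$ strongly. Then $\Ad(a)\s$ is close to
$\lie{u}^-\oplus(\lie{l}\cap\s)$, so that $\lie{k}+\lie{a}_L+\Ad(a)\s=\g$.
Consider the isometric action of $S^\circ$ on $K\backslash G$, whose orbits are
closed. The point $o=Ka$ is fixed by $K_D$. The normal space to the orbit at $o$
is, as a $K_D$-module, a quotient of $\lie{a}_L$, so $K_D$ acts trivially on it.

A shortest geodesic from $o$ to the orbit of $Kg$ is normal to the orbit of $o$.
It therefore ends at a point $K\exp(\xi)a$, where $\xi\in\lie{p}$ is fixed by
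$K_D$ and $|\xi|\leq C+|g|$. With $y:=\exp(\xi)a$ we get $g=kys$ for some
$s\in S^\circ$ with $|s|\leq C(1+|g|)$. Finally $s=lh$ with $l\in L_D$ and
$h\in H^\circ$. The bound for $l$ holds since $\pi$ is algebraic and $L_D\to D$ is
a finite covering. The bound for $h$ follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:main}(2)]
Let $f\in\mathcal{A}(\tau,\nu)$. Right differentiation by $\Z(\lie{l}_D)$
preserves the automorphic forms for the group $\Lambda H^\circ$. We replace $f$ by
the vector of its derivatives by finitely many monomials in generators of
$\Z(\lie{l}_D)$, and $\tau$ by the corresponding multiple. By
Lemma~\ref{Lem:integral} we may then assume that these generators act on $f$ by
matrices which are polynomial in $\nu$ and independent of $f$. For $g\in G$ and
$l',l\in L_D$ we put
\begin{equation*}
\Psi(g,l',l):=\int_{K_D}\tau(k)^{-1}\otimes f(gl'^{-1}kl)\,dk\ \in\ 
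\End(V)\otimes V.
\end{equation*}
If $y$ centralizes $K_D$, then $f(ykl)=\tau(k)f(yl)$. Hence the contraction
$\iota\colon\End(V)\otimes V\to V$ maps $\Psi(y,e,l)$ to $f(yl)$.

For fixed $l$, the map $\Psi(\cdot,\cdot,l)$ solves a system of the
form~\eqref{Eqn:system} on $G\times L_D$ which does not depend on $l$. It is
equivariant under the sum $\lie{e}_0$ of $\h\oplus\{0\}$ and the diagonal of
$\lie{l}_D\oplus\lie{l}_D$. This algebraic subalgebra is spherical. Indeed, let
$\lie{q}_D^-\subset\lie{l}_D$ be opposite to $\lie{q}_0\cap\lie{l}_D$. Then
$\lie{e}_0+(\lie{q}_0\oplus\lie{q}_D^-)$ contains $\lie{l}_D\oplus\lie{l}_D$ and
hence also $\s+\lie{q}_0=\g$. Proposition~\ref{Prop:sph} therefore gives
\begin{equation*}
\Psi(g,l',l)=\Phi(\nu,g,l')J(l),
\end{equation*}
where $J(l)$ is a jet of $\Psi(\cdot,\cdot,l)$ at a fixed point.

The map $J$ is right $\Lambda$-invariant, has moderate growth and solves a system
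of the form~\eqref{Eqn:system} on $L_D$. By Proposition~\ref{Prop:lat} it lies,
for $\nu$ near $\nu_0$, in the span of finitely many maps $J_i(\nu,\cdot)$. We fix
a decomposition $g=kylh$ as in Lemma~\ref{Lem:slice} for every $g\in G$. Then $f$
is a linear combination of the maps
\begin{equation*}
F_i(\nu,g):=\delta(h)\,\tau(k)\,\iota\bigl(\Phi(\nu,y,e)J_i(\nu,l)\bigr),
\end{equation*}
which are holomorphic in $\nu$ and bounded by $Ce^{c|g|}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:main}]
A lattice is Zariski dense, so that Theorem~\ref{Thm:main}(2) applies to it.
Conversely, let $X$ be of finite type. Then $\h+\lie{q}=\g$ by~\eqref{Eqn:crit}.
If $H$ is discrete, this forces $L=G$. Hence $\s=\lie{d}=\g$, and $H$ is a lattice
by Proposition~\ref{Prop:lattice}.

Let $G$ have real rank $1$. If $L\neq G$, then $Q=Q_0$ and $\h$ is spherical. If
$L=G$, then $\s=\g$, so that either $H=G$ or $H$ is discrete.
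\end{proof}

\begin{thebibliography}{KKSS2}

\bibitem[ABB]{ABB} M.~Abert, N.~Bergeron, I.~Biringer, T.~Gelander, N.~Nikolov,
J.~Raimbault and I.~Samet, \emph{On the growth of $L^2$-invariants for sequences
of lattices in Lie groups}, Ann. of Math. \textbf{185} (2017).

\bibitem[AVE]{AVE} E.~M.~Andreev, E.~B.~Vinberg and A.~G.~Elashvili, \emph{Orbits
of greatest dimension in semi-simple linear Lie groups}, Funct. Anal. Appl.
\textbf{1} (1967).

\bibitem[Be]{Be} J.~Bernstein, \emph{On the support of Plancherel measure},
J. Geom. Phys. \textbf{5} (1988).

\bibitem[BL]{BL} J.~Bernstein and E.~Lapid, \emph{On the meromorphic continuation
of Eisenstein series}, J. Amer. Math. Soc. \textbf{37} (2024).

\bibitem[Bo]{Bo} A.~Borel, \emph{Introduction aux groupes arithm\'etiques},
Hermann, 1969.

\bibitem[BT]{BT} A.~Borel and J.~Tits, \emph{\'El\'ements unipotents et
sous-groupes paraboliques de groupes r\'eductifs I}, Invent. Math. \textbf{12}
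(1971).

\bibitem[CM]{CM} D.~Collingwood and W.~McGovern, \emph{Nilpotent orbits in
semisimple Lie algebras}, Van Nostrand Reinhold, 1993.

\bibitem[DKKS]{DKKS} P.~Delorme, F.~Knop, B.~Kr\"otz and H.~Schlichtkrull,
\emph{Plancherel theory for real spherical spaces: construction of the Bernstein
morphisms}, J. Amer. Math. Soc. \textbf{34} (2021).

\bibitem[GaR]{GaR} H.~Garland and M.~S.~Raghunathan, \emph{Fundamental domains for
lattices in ($\RR$-)rank 1 semisimple Lie groups}, Ann. of Math. \textbf{92}
(1970).

\bibitem[GR]{GR} R.~Gunning and H.~Rossi, \emph{Analytic functions of several
complex variables}, Prentice-Hall, 1965.

\bibitem[HC]{HC} Harish-Chandra, \emph{Automorphic forms on semisimple Lie
groups}, Lecture Notes in Math. 62, Springer, 1968.

\bibitem[Ji]{Ji} L.~Ji, \emph{Metric compactifications of locally symmetric
spaces}, Internat. J. Math. \textbf{9} (1998).

\bibitem[Ki]{Ki} B.~Kimelfeld, \emph{Homogeneous domains on flag manifolds},
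J. Math. Anal. Appl. \textbf{121} (1987).

\bibitem[KM]{KM} L.~Knauss and C.~Miebach, \emph{Classification of spherical
algebraic subalgebras of real simple Lie algebras of rank 1}, arXiv:1401.7600.

\bibitem[Kn]{Kn} F.~Knop, \emph{A Harish-Chandra homomorphism for reductive group
actions}, Ann. of Math. \textbf{140} (1994).

\bibitem[KK]{KK} F.~Knop and B.~Kr\"otz, \emph{Reductive group actions},
arXiv:1604.01005.

\bibitem[KKPS]{KKPS} F.~Knop, B.~Kr\"otz, T.~Pecher and H.~Schlichtkrull,
\emph{Classification of reductive real spherical pairs I, II}, arXiv:1609.00963
and arXiv:1703.08048.

\bibitem[KKSS]{KKSS} F.~Knop, B.~Kr\"otz, E.~Sayag and H.~Schlichtkrull,
\emph{Simple compactifications and polar decomposition of homogeneous real
spherical spaces}, Selecta Math. \textbf{21} (2015).

\bibitem[KKSS2]{KKSS2} F.~Knop, B.~Kr\"otz, E.~Sayag and H.~Schlichtkrull,
\emph{Volume growth, temperedness and integrability of matrix coefficients on a
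real spherical space}, arXiv:1407.8006.

\bibitem[KKS]{KKS} F.~Knop, B.~Kr\"otz and H.~Schlichtkrull, \emph{The local
structure theorem for real spherical varieties}, Compos. Math. \textbf{151}
(2015).

\bibitem[KO]{KO} T.~Kobayashi and T.~Oshima, \emph{Finite multiplicity theorems
for induction and restriction}, Adv. Math. \textbf{248} (2013).

\bibitem[KS]{KS} B.~Kr\"otz and H.~Schlichtkrull, \emph{Multiplicity bounds and
the subrepresentation theorem for real spherical spaces}, arXiv:1309.0930.

\bibitem[Le1]{Le1} E.~Leuzinger, \emph{Kazhdan's property (T), $L^2$-spectrum and
isoperimetric inequalities for locally symmetric spaces}, Comment. Math. Helv.
\textbf{78} (2003).

\bibitem[Le2]{Le2} E.~Leuzinger, \emph{Tits geometry, arithmetic groups, and the
proof of a conjecture of Siegel}, J. Lie Theory \textbf{14} (2004).

\bibitem[Ma]{Ma} G.~A.~Margulis, \emph{Discrete subgroups of semisimple Lie
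groups}, Springer, 1991.

\bibitem[Mu]{Mu} G.~Mui\'c, \emph{On a construction of certain classes of cuspidal
automorphic forms via Poincar\'e series}, Math. Ann. \textbf{343} (2009).

\bibitem[Pe]{Pe} R.~Penney, \emph{Abstract Plancherel theorems and a Frobenius
reciprocity theorem}, J. Funct. Anal. \textbf{18} (1975).

\bibitem[St]{St} G.~Stuck, \emph{Growth of homogeneous spaces, density of discrete
subgroups and Kazhdan's property (T)}, Invent. Math. \textbf{109} (1992).

\end{thebibliography}

\end{document}
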